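\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\bs}{\boldsymbol}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HT}{\textnormal{HT}}
\newcommand{\adj}{\textnormal{adj}}
\newcommand{\op}{o_{\mathbb{P}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\risk}{Risk}
\DeclareMathOperator{\type}{type}

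\title{\bf Optimal design and analysis of experiments under approximate neighborhood interference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Regression adjustment and covariate balancing are the standard ways of making a randomized experiment more precise. Both have been extended to network experiments under approximate neighborhood interference (ANI), where the influence of distant units is small but need not vanish. The existing guarantees compare adjustments built from the same auxiliary variables, and leave open how much precision can be gained by any means.
In this paper, we determine this limit exactly for populations generated by independent unit-level shocks. The local asymptotic minimax risk for an exposure effect, over all designs and all estimators, is the variance of the interaction between treatments and shocks in the Horvitz--Thompson estimator. The lower bound holds on every connected network with bounded moments of neighborhood sizes, expanders included, and it concerns the design-based risk at individual finite populations. When mean outcomes are determined by observed network surroundings, the bound is attained by independent randomization followed by an explicit regression adjustment. This adjustment does no asymptotic harm at any population satisfying the ANI condition. In contrast, Neyman allocation, pairing of neighbors and small clusters cannot improve on it.
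\end{abstract}

\section{Introduction}\label{sec:intro}

When the units of a randomized experiment are linked by a network, treating one of them can change the outcomes of others. Exposure mappings \citep{aronow2017} turn such spillovers into well-defined estimands. The approximate neighborhood interference (ANI) assumption of \citet{leung2022} makes these estimands estimable from a single network without a structural model. It asks only that the influence of a treatment fade with network distance, so it allows endogenous peer effects, for which no finite range of interference exists.

Exposure effects are often estimated imprecisely, and recent work uses pretreatment information to reduce their variance. \citet{gao2025} extended the regressions of Fisher and \citet{lin2013} to ANI. \citet{lu2024} showed that these regressions can do harm. They introduced auxiliary variables, which may depend on the covariates, the network and the assignment, and gave an adjustment that is optimal within a linear class. They also conjectured that balancing such variables at the design stage would be useful. \citet{zhang2026} then analyzed rerandomization on auxiliary variables and showed that it approaches the corresponding linear adjustment.

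These results do not say how far a procedure is from the best possible one. Without interference, the answer is given by the bounds of \citet{godambe1965} and \citet{hahn1998}, and by the extension to general designs of \citet{armstrong2022}. A network offers more options. One can adjust nonlinearly, use the outcomes of nearby units as predictors, fit a peer effects model, or correlate the treatments of neighbors. To our knowledge, no efficiency bound that covers these options is available under ANI, even for a fixed design.

In this paper, we find the bound and attain it. The answer has three parts. First, suppose that the population is generated by independent unit-level shocks, which may spread through the network in a nonlinear and heterogeneous way. The centered Horvitz--Thompson estimator splits into three orthogonal terms. The term explained by the assignment can be removed by adjustment. The term explained by the shocks is shared with the estimand. We prove that the variance of the remaining interaction term is a lower bound for every estimator. No linearity, unbiasedness or regularity is required of the estimator, and the network need not be divisible into weakly connected clusters.

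Second, the same bound holds for every design, provided that the connected components of the network are large. Rerandomization, matching and optimized assignment therefore cannot go below it. Moreover, designs that change the local distribution of treatments everywhere, such as Neyman allocation or pairing of neighbors, admit no finite bound at the $n^{-1/2}$ scale. Both statements are false when interference is known to be absent.

Third, we give a ridge adjustment that accepts any number of auxiliary variables. It is asymptotically normal and does no asymptotic harm at any fixed population satisfying the ANI condition. With one universal choice of auxiliary variables, it attains the bound whenever mean outcomes are determined by the observed surroundings of the units. In this sense, adjusting for auxiliary variables exhausts the available gains in precision.

All risks below are design-based: potential outcomes are fixed and only the assignment is random. The shock model serves to say which finite populations are typical. Section~\ref{sec:framework} sets up the framework and reviews earlier optimality results. Section~\ref{sec:lower} presents the lower bounds, Section~\ref{sec:upper} presents the efficient adjustment, and Section~\ref{sec:conclusion} concludes. All proofs are in the Supplementary Material.

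\section{Framework, notation and related work}\label{sec:framework}

\subsection{Framework}

Units $1,\ldots,n$ form a known undirected network with path distance $\ell(i,j)$. Let $\cN(i,s)=\{j:\ell(i,j)\le s\}$ and $N_i(s)=|\cN(i,s)|$, and let $\cN(i,\infty)$ be the connected component of $i$. Write
\[
M_n(s,q)=\frac1n\sum_{i}N_i(s)^q,\qquad M_n^\partial(s)=\frac1n\,|\{(i,j):\ell(i,j)=s\}|.
\]
A variable indexed by $i$ is \emph{$s$-local} if it depends only on the treatments and other unit-level inputs in $\cN(i,s)$. All quantities may depend on $n$.

A \emph{population} $Y$ is a table of potential outcomes $Y_i(d)\in[-1,1]$, $d\in\{0,1\}^n$. Under the reference law $P$, the treatments $D_i$ are independent Bernoulli variables with means $p_i\in(0,1)$. Unless another law is indicated, $D$ has law $P$. Let $\bs T_i$ be a known exposure mapping, and let $\pi_i(\bs t)=P(\bs T_i=\bs t)$. For two exposure values $\bs t$ and $\bs t'$, put
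\[
w_i=\frac{\bs 1(\bs T_i=\bs t)}{\pi_i(\bs t)}-\frac{\bs 1(\bs T_i=\bs t')}{\pi_i(\bs t')},\qquad
\tau(Y)=\frac1n\sum_i\E\{w_iY_i(D)\}.
\]
This is the exposure effect of \citet{leung2022}. The Horvitz--Thompson estimator is $\hat\tau_\HT=n^{-1}\sum_iw_iY_i(D)$, and we write $Z_Y=n^{1/2}\hat\tau_\HT$.

\begin{assumption}[Exposure mapping]\label{a:exposure}
For some fixed $K$, each $\bs T_i$ is $K$-local. The probabilities $\pi_i(\bs t)$ and $\pi_i(\bs t')$ are bounded away from zero.
\end{assumption}

\begin{assumption}[Sparse network]\label{a:sparse}
$M_n(s,q)=O(1)$ for all fixed $s$ and $q$.
\end{assumption}

We use Assumption~\ref{a:exposure} only to ensure that $w_i$ is bounded and $K$-local. Assumption~\ref{a:sparse} holds for all networks of bounded degree. It also allows unbounded degrees with light tails, as in sparse Erd\H{o}s--R\'enyi and random geometric graphs.

A \emph{procedure} consists of a design $Q$, which is any distribution on $\{0,1\}^n$, and an estimator $\hat\tau$, which is any function of the assignment and the observed outcomes. Both may use the network and the covariates. The normalized risk is
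\[
\risk(Q,\hat\tau;Y)=n\,\E_{D\sim Q}\big[\{\hat\tau(D,Y(D))-\tau(Y)\}^2\big].
\]
The estimand is always defined by $P$, whichever design is run. By Jensen's inequality, nothing is gained by randomizing the estimator.

\subsection{Approximate neighborhood interference and population models}

Let $\theta_{i,s}(Y)=\inf_g\E|Y_i(D)-g(D)|$, where $g$ ranges over functions of the treatments in $\cN(i,s)$. Up to a factor of two, this is the resampling coefficient of \citet{leung2022} for unit $i$. Put $h_{ij}=\lceil\ell(i,j)/2\rceil-1$, so that the neighborhoods of $i$ and $j$ of radius $h_{ij}$ are disjoint. Define
\[
\kappa_b(Y)=\frac1n\sum_{i,j}\theta_{i,\max(b,h_{ij})}(Y),\qquad
\cY_n(\rho)=\{Y:\kappa_b(Y)\le\rho_b\text{ for all }b\ge0\}.
\]
Here $\rho=(\rho_b)$ is an \emph{envelope}, that is, a nonincreasing positive sequence that tends to zero. Membership of $\cY_n(\rho)$ is our ANI condition. It holds with $\rho_b=O(\theta_b^a)$ if $\theta_{i,s}(Y)\le\theta_s\downarrow0$ and $\sum_sM_n^\partial(s)\theta_{\lceil s/2\rceil-1}^{1-a}=O(1)$ for some $a\in(0,1)$. Here and below, $\theta_s=1$ for $s<0$. Apart from the rounding of $s/2$, these conditions are Assumptions~4 and~7(i) of \citet{lu2024}.

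No lower bound can hold at one prescribed population, since a constant estimator is exact there. We therefore consider populations of the form
\[
Y^\eps_i(d)=f_i(d,\eps),
\]
where the shocks $\eps_1,\ldots,\eps_n$ are independent, unobserved and independent of the assignment. Without loss of generality they are uniform on $[0,1]$. The measurable functions $f_i$ take values in $[-1,1]$. They may differ across units and may depend in any way on the network, the covariates and other fixed characteristics. Define $\theta_{i,s}(f)$ and $\kappa_b(f)$ as above, with $(D_j,\eps_j)$ in place of $D_j$.

\begin{assumption}[Population model]\label{a:model}
There are $a\in(0,1)$ and a sequence $1\ge\theta_s\downarrow0$ such that $\theta_{i,s}(f)\le\theta_s$ for all $n,i,s$, and $\sum_{s}M_n^\partial(s)\,\theta_{\lfloor s/2\rfloor-k}^{1-a}=O(1)$ for every fixed integer $k\ge0$.
\end{assumption}

Assumption~\ref{a:model} is the usual ANI condition, applied to shocks as well as treatments. For bounded degrees, the case $k=0$ implies the others. The assumption gives
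\begin{equation}\label{eq:kappa}
\E\,\kappa_b(Y^\eps)\le\kappa_b(f)\le C\theta_b^a .
\end{equation}

Finally, let $\dist(Y,Y')=n^{-1}\sum_i\E|Y_i(D)-Y_i'(D)|$. Following \citet{hajek1972}, we judge a procedure at $Y$ by its largest risk nearby:
\[
\mathcal R_n(Q,\hat\tau;Y,\rho,\delta)=\sup\{\risk(Q,\hat\tau;Y'):Y'\in\cY_n(\rho),\ \dist(Y,Y')\le\delta\},
\]
with $\sup\emptyset=0$. We will always let $\delta$ tend to zero with $n$.

\subsection{Existing optimality results under interference}

Under ANI, the adjustments of \citet{lu2024} and \citet{zhang2026} are optimal among linear combinations of given auxiliary variables. \citet{fan2025} optimize over a class of nonparametric adjustments for the direct effect in a graphon model. \citet{zhao2026} optimizes over a family of control variates for a correctly specified exposure mapping. These results do not bound the risk of estimators outside the class considered.

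\citet{kandiros2026} and \citet{karwa2026} do optimize over all designs and estimators. They study worst-case risk under a known interference structure, chiefly its rate. \citet{faridani2022} obtain the optimal rate for a global effect under decaying interference, over all designs and linear estimators. In our setting the rate is $n^{-1/2}$. The gain from covariates lies in the constant and depends on the population, so a local bound is needed.

The closest earlier idea comes from stationary Gibbs fields on lattices. There, the empirical mean of a local statistic is efficient once the model permits interactions of sufficient range \citep{greenwood1999,janzura2014}. We need a version of this phenomenon without stationarity or lattice geometry, for a finite-population estimand, and for all designs at once.

\section{The efficiency bound over all designs and estimators}\label{sec:lower}

\subsection{The ideal adjustment}

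Let $Z=n^{-1/2}\sum_iw_if_i(D,\eps)$. Its analysis of variance decomposition is
\[
Z=\E Z+Z_D+Z_\eps+Z_\times,\qquad Z_D=\E(Z\mid D)-\E Z,\quad Z_\eps=\E(Z\mid\eps)-\E Z .
\]
Since $n^{1/2}\tau(Y^\eps)=\E Z+Z_\eps$, the normalized error of $\hat\tau_\HT$ is $Z_D+Z_\times$. An analyst who knew $f$ could subtract $Z_D$. The average risk that remains is
\begin{equation}\label{eq:v}
v_n=\E Z_\times^2=\E\big\{Z-\E(Z\mid D)-\E(Z\mid\eps)+\E Z\big\}^2 .
\end{equation}

\begin{example}[No interference]\label{ex:sutva}
Let $T_i=D_i$, and let $f_i$ depend only on $(d_i,\eps_i)$. Then
\[
v_n=\frac1n\sum_i\Big[\frac{\Var Y_i(1)}{p_i}+\frac{\Var Y_i(0)}{1-p_i}-\Var\{Y_i(1)-Y_i(0)\}\Big],
\]
which is Neyman's variance formula applied to the unpredictable parts of the outcomes.
\end{example}

\begin{example}[Linear-in-means]\label{ex:lim}
Let $\bs O$ be the row-normalized adjacency matrix of a network without isolated units, and let
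\[
Y(d)=(\bs I-\alpha_1\bs O)^{-1}(\alpha_0\bs 1+\alpha_2\bs Od+\alpha_3d+\bs X\alpha_4+\bs e),\qquad|\alpha_1|<1 .
\]
Suppose that the covariates are bounded and the errors $e_i$ are bounded and i.i.d.\ with variance $\sigma_e^2$, on a scale for which $|Y_i|\le1$. Assumption~\ref{a:model} holds if $M_n^\partial(s)\le Cg^s$ with $g^2|\alpha_1|<1$. With $\bs w=(w_1,\ldots,w_n)^\top$,
\[
v_n=\sigma_e^2\,n^{-1}\,\E\big\|(\bs I-\alpha_1\bs O^\top)^{-1}\bs w\big\|^2 .
\]
\end{example}

\subsection{No procedure improves on the ideal adjustment}

We show that every procedure has risk at least about $v_n$ at some population very close to the realized one. The populations needed for this have a simple form.

\begin{definition}\label{def:alter}
A population $Y'$ is an \emph{$r$-alteration} of $Y^\eps$ if $Y'(d)=f(d,\eps'(d))$ for all $d$, where every $\eps_j'(d)$ is $r$-local in $d$, and $\eps'_j(d)\equiv\eps_j$ for all but $n^{1/2}\log n$ units $j$.
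\end{definition}

\begin{assumption}[Large components]\label{a:components}
The size of the smallest connected component tends to infinity.
\end{assumption}

\begin{theorem}\label{thm:lower}
Suppose that Assumptions~\ref{a:exposure}--\ref{a:components} hold, and let $\gamma>0$. There are a radius $r_0$, an envelope $\rho$ and a sequence $\delta_n\to0$ with the following property. For every sequence of procedures $(Q_n,\hat\tau_n)$, with probability tending to one over $\eps$, there is an $r_0$-alteration $Y'$ of $Y^\eps$ such that
\[
Y'\in\cY_n(\rho),\qquad\dist(Y^\eps,Y')\le\delta_n,\qquad\risk(Q_n,\hat\tau_n;Y')\ge v_n-\gamma .
\]
In particular, $\prob\{\mathcal R_n(Q_n,\hat\tau_n;Y^\eps,\rho,\delta_n)\ge v_n-\gamma\}\to1$. For procedures with $Q_n=P$, Assumption~\ref{a:components} is not needed.
\end{theorem}

The procedures in Theorem~\ref{thm:lower} may use full knowledge of $f$. The bound holds near almost every realized population, which is stronger than a bound on the average risk.

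The restriction to alterations matters for designs other than $P$. Both $\cY_n(\rho)$ and $\dist$ are defined through $P$, so they would permit large changes at assignments that are rare under $P$. Theorem~\ref{thm:lower} does not use this freedom. Suppose, as in Example~\ref{ex:lim}, that $f_i$ changes by at most $\theta_s$ when its inputs outside $\cN(i,s)$ are changed arbitrarily. Then $|Y_i'(d)-Y_i'(d')|\le\theta_{s-r_0}$ for all $i$ and all $d,d'$ that agree on $\cN(i,s)$, and $n^{-1}\sum_i\max_d|Y_i'(d)-Y_i^\eps(d)|\to0$. Thus $Y'$ satisfies ANI, and is close to $Y^\eps$, under every design. If $f$ has a finite range, so does $Y'$.

The proof lets a few shocks respond to nearby treatments, in a way that tilts the law of the shocks in the direction of $Z_\times$. A well-chosen assignment could be unusually informative about this tilt. We therefore switch the tilt off in each region where the assignment does not resemble a draw from $P$. The switch is local, so it preserves ANI, and it barely affects the estimand. It caps the Fisher information at every assignment, and hence under every design.

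\subsection{Designs that change the local distribution of treatments}

The same switch shows that many familiar designs do much worse than the bound.

\begin{theorem}\label{thm:rigid}
Suppose that Assumptions~\ref{a:exposure}--\ref{a:components} hold and $\liminf_nv_n>0$. Suppose that for some fixed $s_0$ and $\delta_0>0$ the designs $Q_n$ satisfy:
(i) the treatments in any two sets of units at distance greater than $s_0$ are independent;
(ii) for every $j$, the laws of the treatments in $\cN(j,s_0)$ under $Q_n$ and $P$ are at total variation distance at least $\delta_0$.
Then, for every constant $R_0$ and all estimators, the conclusion of Theorem~\ref{thm:lower} holds for these designs with $R_0$ in place of $v_n-\gamma$.
\end{theorem}

Theorem~\ref{thm:rigid} covers independent assignment with probabilities bounded away from the $p_i$. When the $p_i$ are bounded away from $0$ and $1$, it also covers pairing of neighbors, and randomization of clusters of bounded diameter with at least two units each. The next example shows that both theorems reflect the unknown range of interference.

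\begin{example}\label{ex:cycle}
Take a cycle of even length, with $p_i=1/2$ and $T_i=D_i$. Let $Y_i(d)=k^{-1}\sum_{l=1}^ke_{i+l}$ for independent random signs $e_j$, so that $v_n=4/k$. If interference were known to be absent, one could treat one unit at random in each of $n/2$ adjacent pairs. The risk of $\hat\tau_\HT$ would then tend to $4/k^2$. One could also keep the design $P$ and use $n^{-1}\sum_iw_i(Y_i-Y_{i-1})$, whose risk tends to $8/k^2$. These gains are arbitrarily large as $k$ grows. By Theorem~\ref{thm:lower}, no part of them can be guaranteed under ANI, although this population has no interference at all.
\end{example}

Assumption~\ref{a:components} cannot simply be dropped for general designs. In a network without edges, every population in $\cY_n(\rho)$ is free of interference, and Neyman allocation can reduce the variance in Example~\ref{ex:sutva}.

\section{Attaining the bound with general auxiliary variables}\label{sec:upper}

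\subsection{A ridge adjustment with any number of auxiliary variables}

From now on the design is $P$. Let $\lambda_n=n^{-1/20}$, and let $b_n$ be the largest integer $b\le\log n$ with $\max_iN_i(2b)\le n^{1/20}$. Assumption~\ref{a:sparse} gives $\max_iN_i(s)=O(n^{1/21})$ for every fixed $s$, so $b_n\to\infty$. The exponents are chosen for convenience. Neither tuning parameter depends on the decay of interference.

\begin{assumption}[Auxiliary variables]\label{a:aux}
Each $\bs G_i$ is a known, $b_n$-local function of $D$, with values in the Euclidean unit ball of some dimension $q_n$.
\end{assumption}

As in \citet{lu2024}, $\bs G_i$ may depend on the covariates and the network. There is no restriction on $q_n$. Define
\[
\bs W=n^{-1/2}\sum_i(\bs G_i-\E\bs G_i),\qquad\bs\Sigma=\Cov(\bs W),\qquad\bs H_i=n^{1/2}\,\E(\bs W\mid D_{\cN(i,b_n)}).
\]
These involve no outcomes and are determined by the design and the realized assignment. Our estimator is
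\begin{equation}\label{eq:estimator}
\hat\tau_\adj=\hat\tau_\HT-n^{-1/2}\hat{\bs\beta}^\top\bs W,\qquad
\hat{\bs\beta}=(\bs\Sigma+\lambda_n\bs I)^{-1}\hat{\bs c},\qquad
\hat{\bs c}=\frac1n\sum_iw_iY_i\bs H_i .
\end{equation}
Centering at design expectations follows \citet{zhang2026}. The covariance of $\hat\tau_\HT$ with a control variate is linear in the outcomes and hence estimable, a fact used by \citet{middleton2018} and \citet{zhao2026}. The conditional expectation in $\bs H_i$ makes the resulting truncation error independent of the dimension.

\begin{theorem}\label{thm:noharm}
Suppose that Assumptions~\ref{a:exposure}, \ref{a:sparse} and~\ref{a:aux} hold. Fix an envelope $\rho$, and write $\sigma_n^2(Y)=\risk(P,\hat\tau_\adj;Y)$. Uniformly over $Y\in\cY_n(\rho)$:
\begin{itemize}
\item[(i)] $\sigma_n^2(Y)\le\min_{\bs\beta}\{\Var(Z_Y-\bs\beta^\top\bs W)+\lambda_n\|\bs\beta\|^2\}+o(1)$;
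\item[(ii)] if $\sigma_n(Y)$ is bounded away from zero, then $n^{1/2}\{\hat\tau_\adj-\tau(Y)\}/\sigma_n(Y)$ converges in distribution to the standard normal law;
\item[(iii)] the statistic $\hat\Gamma=2\hat{\bs\beta}^\top\hat{\bs c}-\hat{\bs\beta}^\top\bs\Sigma\hat{\bs\beta}$ is nonnegative, and $\hat\Gamma=\Var(Z_Y)-\sigma_n^2(Y)+\op(1)$.
\end{itemize}
\end{theorem}

Theorem~\ref{thm:noharm} uses no population model. Taking $\bs\beta=\bs0$ in (i) shows that the adjustment does no harm. Part (iii) supports inference. If $\hat\sigma_\HT^2$ is any asymptotically conservative estimator of $\Var(Z_Y)$, then $\hat\sigma_\HT^2-\hat\Gamma$ is asymptotically conservative for $\sigma_n^2(Y)$, with the same excess. The whole gain in precision therefore carries over to the Wald interval.

\subsection{Efficiency and a universal choice of auxiliary variables}

\begin{assumption}[Richness]\label{a:rich}
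For every $\eta>0$ there are vectors $\bs\beta_n$ with $\|\bs\beta_n\|=O(1)$ and $\limsup_n\Var(Z_D-\bs\beta_n^\top\bs W)\le\eta^2$.
\end{assumption}

\begin{theorem}\label{thm:attain}
Under Assumptions~\ref{a:exposure}--\ref{a:model}, \ref{a:aux} and~\ref{a:rich}, for every envelope $\rho$ and every $\delta_n\to0$,
\[
\mathcal R_n(P,\hat\tau_\adj;Y^\eps,\rho,\delta_n)\le v_n+\op(1).
\]
\end{theorem}

Theorems~\ref{thm:lower} and~\ref{thm:attain} match. Together they show that $v_n$ is the exact local asymptotic minimax risk over all designs and estimators, and that $(P,\hat\tau_\adj)$ attains it.

It remains to supply auxiliary variables that are rich enough without knowledge of $f$. Suppose that the covariates $\bs X_i$ lie in a unit cube of fixed dimension. Let $\type_s(i)$ be the isomorphism class of the subnetwork on $\cN(i,s)$, rooted at $i$, in which each unit $j$ is marked with $D_j$ and with $\lfloor2^s\bs X_j\rfloor$. Set
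\begin{equation}\label{eq:universal}
\bs G_i=\big(2^{-s}\,\bs 1\{\type_s(i)=u\}\big)_{1\le s\le b_n,\ u},
\end{equation}
where $u$ ranges over the types that can occur. This choice satisfies Assumption~\ref{a:aux}. Write $\bar Y_i(d)=\E f_i(d,\eps)$, and call the model \emph{homogeneous} if
\[
\lim_{s\to\infty}\limsup_{n\to\infty}\ \inf_\psi\ \frac1n\sum_i\E\big|w_i\bar Y_i(D)-\psi\{\type_s(i)\}\big|=0 .
\]
Homogeneity says that units with nearly the same surroundings have nearly the same mean weighted outcome. It requires no functional form and no rate of approximation. It holds in Example~\ref{ex:lim} when the $p_i$ are equal and the exposure is a function of the unlabeled $K$-neighborhood and its treatments.

\begin{proposition}\label{prop:universal}
Suppose that Assumptions~\ref{a:exposure}--\ref{a:model} hold, the $p_i$ are all equal, and the model is homogeneous. Then the auxiliary variables \eqref{eq:universal} satisfy Assumption~\ref{a:rich}.
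\end{proposition}

A single procedure is therefore efficient for all homogeneous models, and does no harm outside them. The variables \eqref{eq:universal} are meant to establish attainability. In samples of moderate size, one would add variables from a working model, such as $w_i(\bs O^kD)_i$ and $w_i(\bs O^k\bs X)_i$ in Example~\ref{ex:lim}.

\section{Conclusion}\label{sec:conclusion}

We have determined how precisely an exposure effect can be estimated under ANI. The limit is the interaction variance \eqref{eq:v}. No design or estimator improves on it, and independent randomization followed by regression on auxiliary variables attains it. To first order, a further gain requires better pretreatment information or a stronger assumption about interference.

Our results have three limitations. They are asymptotic, so balancing designs may still help in finite samples. They concern sparse networks and shocks that are independent given the pretreatment information. Finally, they concern mean squared error. The bound $v_n$ is not identified in general, as Example~\ref{ex:sutva} shows, and we do not determine the shortest valid confidence interval.

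\newpage
\appendix
\centerline{\Large\bf SUPPLEMENTARY MATERIAL}
\vspace{3mm}

\noindent Section~\ref{sec:A} collects variance bounds and the cited inequalities.

\noindent Section~\ref{sec:B} proves Theorems~\ref{thm:lower} and~\ref{thm:rigid}.

\noindent Section~\ref{sec:C} proves Theorems~\ref{thm:noharm} and~\ref{thm:attain} and Proposition~\ref{prop:universal}.

\section{Preliminary results}\label{sec:A}

In this section, $F_1,\ldots,F_n$ are functions of independent unit-level inputs. We write $F_i^{(b)}$ for the conditional expectation of $F_i$ given the inputs in $\cN(i,b)$. We define $\theta_{i,s}(F)$ as in the main text, with constant approximants when $s=-1$. Conditional expectation is a contraction in $L^1$, so $\E|F_i-F_i^{(b)}|\le2\theta_{i,b}(F)$.

\begin{lemma}\label{lem:var}
(i) If the $F_i$ are $s$-local, then $\Var(\sum_{i\in\cC}F_i)\le\sum_{i\in\cC}N_i(2s)\,\E F_i^2$ for every set $\cC$. If also $|F_i|\le C_0$, then
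\[
\Var\Big(n^{-1/2}\sum_iF_i\Big)\le\Big\{C_0^3\,M_n(2s,2)\,\frac1n\sum_i\E|F_i|\Big\}^{1/2}.
\]
(ii) If the $F_i$ are vectors with $\|F_i\|\le C_0$, then
\[
\E\Big\|n^{-1/2}\sum_i(F_i-\E F_i)\Big\|^2\le\frac{4C_0}n\sum_{i,j}\theta_{i,h_{ij}}(F).
\]
(iii) Under Assumption~\ref{a:exposure}, for all $b\ge K$ and all populations $Y,Y'$,
\begin{align}
\Var(Z_Y-Z_{Y^{(b)}})&\le C\kappa_b(Y),\label{eq:loc}\\
\Var(Z_Y-Z_{Y'})&\le C\big[\kappa_b(Y)+\kappa_b(Y')+\{M_n(2b,2)\dist(Y,Y')\}^{1/2}\big].\label{eq:cont}
\end{align}
The same bounds hold for arrays, such as $f$, that are functions of $(D,\eps)$.
\end{lemma}

\begin{proof}
For (i), terms at distance greater than $2s$ are independent, and the others satisfy $|\Cov(F_i,F_j)|\le(\E F_i^2+\E F_j^2)/2$. The second claim follows from the Cauchy--Schwarz inequality and $(\E F_i^2)^2\le C_0^3\E|F_i|$.

For (ii), take $h_{ij}$-local approximants $g_i$ and $g_j$. They are independent, and may be taken to have norm at most $C_0$. Interpreting covariance as the expected inner product of centered vectors, we have
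\[
|\Cov(F_i,F_j)|\le|\Cov(F_i-g_i,F_j)|+|\Cov(g_i,F_j-g_j)|\le2C_0(\E\|F_i-g_i\|+\E\|F_j-g_j\|).
\]
Take infima and sum over $i$ and $j$.

For \eqref{eq:loc}, apply (ii) to $F_i=w_i(Y_i-Y_i^{(b)})$. We have $\theta_{i,h}(F)\le C\theta_{i,h}(Y)$ when $h\ge b$, and $\theta_{i,h}(F)\le\E|F_i|\le C\theta_{i,b}(Y)$ when $h<b$. For \eqref{eq:cont}, apply (ii) to $F_i=w_i(Y_i-Y_i')$. Pairs with $h_{ij}\ge b$ give the first two terms. The other pairs have $\ell(i,j)\le2b$ and contribute at most $Cn^{-1}\sum_iN_i(2b)\E|Y_i-Y_i'|$. The Cauchy--Schwarz inequality bounds this by the last term.
\end{proof}

Taking $Y'=0$ in \eqref{eq:cont} and using Assumption~\ref{a:sparse} shows that $\Var(Z_Y)$ is bounded on $\cY_n(\rho)$. Likewise, $v_n\le\Var(Z)=O(1)$ under Assumptions~\ref{a:exposure}--\ref{a:model}.

We also use three published inequalities.

\emph{Van Trees' inequality} \citep{gill1995}. Consider a family of positive densities that is smooth in $t\in[-M,M]$, with Fisher information $\mathcal I(t)$. If $t$ has prior density $M^{-1}\cos^2\{\pi t/(2M)\}$, then every estimator satisfies $\E(\hat t-t)^2\ge\{\E\,\mathcal I(t)+\pi^2/M^2\}^{-1}$.

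\emph{Marton's inequality} \citep[Chapter~8]{boucheron2013}. Let $\omega$ have $n$ independent coordinates, and let $\Omega$ be an event of probability at least $c_0>0$. There is a coupling of $\omega$ with a vector $\omega'$, distributed as $\omega$ given $\Omega$, such that $\E|\{j:\omega_j\ne\omega_j'\}|\le\{n\log(1/c_0)/2\}^{1/2}$.

\emph{Normal approximation} \citep[Section~3.2]{ross2011}. Let the centered variables $F_i$ have a dependency graph whose closed neighborhoods have size at most $N$, and let $\sigma^2=\Var(\sum_iF_i)$. The Wasserstein distance between $\sigma^{-1}\sum_iF_i$ and the standard normal law is at most $N^2\sigma^{-3}\sum_i\E|F_i|^3+3N^{3/2}\sigma^{-2}(\sum_i\E F_i^4)^{1/2}$.

\section{Proofs of Theorems~\ref{thm:lower} and~\ref{thm:rigid}}\label{sec:B}

Fix $M\ge1$ and $\eta\in(0,1/2)$, to be chosen in Step~5. Constants $C$ depend only on the assumptions. Constants $C'$ may also depend on $M$, $\eta$, the integers $r$ and $L$ of Step~1 and, from Step~3 on, the integer $m$ of Step~2. All $o(1)$ terms are uniform in the assignment $d$, the parameter $t\in[-M,M]$ and the procedure. We write $\|\cdot\|_2$ for the $L^2$ norm under $D\sim P$ and uniform $\eps$. Subscripts on $\E$ indicate the variables being integrated.

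\subsection{Proof of Theorem~\ref{thm:lower}}

\paragraph{Step 1: a local martingale approximation.}
For integers $r\ge\max(K,1)$ and $L$, let
\[
\mathcal L=\{i:N_i(3r)\le L\},\qquad Z^\circ=n^{-1/2}\sum_{i\in\mathcal L}w_if_i^{(r)}.
\]
The fraction of units outside $\mathcal L$ is at most $M_n(3r,1)/L$. By \eqref{eq:kappa}, \eqref{eq:loc} and Lemma~\ref{lem:var}(i), we can choose $r$, and then $L$, so that $\Var(Z-Z^\circ)\le\eta^2$ for all $n$. Let $U=Z^\circ_\eps$ and $S=Z^\circ_\times$ be the shock and interaction components of $Z^\circ$. These are orthogonal projections, so
\begin{equation}\label{eq:US}
\|U-Z_\eps\|_2\le\eta,\qquad\|S-Z_\times\|_2\le\eta .
\end{equation}
Decomposing term by term gives $U=n^{-1/2}\sum_{i\in\mathcal L}U_i$ and $S=n^{-1/2}\sum_{i\in\mathcal L}S_i$, where $U_i$ and $S_i$ are $r$-local and bounded by $C$.

Call two units \emph{linked} if both lie in $\cN(i,r)$ for some $i\in\mathcal L$. If $j\in\cN(i,r)$ with $i\in\mathcal L$, then all units linked to $j$ lie in $\cN(i,3r)$. Each unit is thus linked to at most $L$ units, counting itself. We may therefore color the units with $L$ colors so that distinct linked units get different colors. Relabel the units in order of color. The \emph{parents} of $j$ are the units of smaller color linked to $j$. Define
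\[
\Delta_j(d,\eps)=n^{1/2}\big\{\E(S\mid D=d,\eps_1,\ldots,\eps_j)-\E(S\mid D=d,\eps_1,\ldots,\eps_{j-1})\big\}.
\]
Only the terms $S_i$ with $i\in\mathcal L\cap\cN(j,r)$ contribute, and there are at most $L$ of them. Hence $|\Delta_j|\le\bar\Delta$ for a constant $\bar\Delta=CL$. Moreover, $\Delta_j$ is $2r$-local, and it depends on the shocks only at $j$ and its parents. Since $\E(S\mid D)=\E(S\mid\eps)=0$,
\[
S=n^{-1/2}\sum_j\Delta_j,\qquad\int_0^1\Delta_j\,\mathrm d\eps_j=0,\qquad\E(\Delta_j\mid\eps)=0 .
\]
Put
\[
I_j(d)=\E_\eps\Delta_j(d,\eps)^2,\qquad c_j(d)=\E_\eps\Big\{\Delta_j(d,\eps)\sum_{i\in\mathcal L}U_i(\eps)\Big\}.
\]
Only $i\in\mathcal L\cap\cN(j,r)$ contribute to $c_j$, because the other $U_i$ do not involve $\eps_j$. So $I_j$ and $c_j$ are $2r$-local and bounded by $C'$. They satisfy $n^{-1}\sum_j\E I_j(D)=\|S\|_2^2$ and $\E c_j(D)=0$.

\paragraph{Step 2: switching off atypical regions.}
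Fix an integer $m$. By Assumption~\ref{a:components}, $N_i(m)\ge m$ for all $i$ when $n$ is large. Take a maximal set of centers with pairwise distances greater than $2m$, and assign each unit to a nearest center. Each resulting cell $\cC$ contains the $m$-neighborhood of its center and lies within the $2m$-neighborhood. Call $\cC$ \emph{typical at $d$} if
\[
\Big|\sum_{j\in\cC}\{I_j(d)-\E I_j(D)\}\Big|\le\eta|\cC|\qquad\text{and}\qquad\Big|\sum_{j\in\cC}c_j(d)\Big|\le\eta|\cC| .
\]
Let $\chi_j(d)$ indicate that the cell of $j$ is typical at $d$. This indicator is $(4m+2r)$-local. By Chebyshev's inequality and Lemma~\ref{lem:var}(i), a cell is atypical with $P$-probability at most $C'|\cC|^{-2}\sum_{j\in\cC}N_j(4r)$. Hence
\[
\frac1n\sum_jP\{\chi_j(D)=0\}\le C'M_n(4r,1)/m,
\]
where $C'$ does not depend on $m$. Define
\[
\tilde S=n^{-1/2}\sum_j\chi_j\Delta_j,\qquad I(d)=\frac1n\sum_j\chi_j(d)I_j(d),\qquad c(d)=\frac1n\sum_j\chi_j(d)c_j(d).
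\]
The $\Delta_j$ are orthogonal given $D$, so $\|\tilde S-S\|_2^2=n^{-1}\sum_j\E\{(1-\chi_j)I_j\}$. Choose $m$ so that this is at most $\eta^2$. For \emph{every} $d$, the definition of a typical cell gives $I(d)\le\|S\|_2^2+\eta$ and $|c(d)|\le\eta$. Together with \eqref{eq:US}, this shows that for every design $Q_n$,
\begin{equation}\label{eq:info}
\|\tilde S-Z_\times\|_2\le2\eta,\qquad\E_{d\sim Q_n}I(d)\le v_n+C\eta,\qquad\E_{d\sim Q_n}|c(d)|\le\eta+o(1).
\end{equation}

If Assumption~\ref{a:components} is not imposed and $Q_n=P$, set $\chi_j\equiv1$ and $m=0$ instead. Then \eqref{eq:info} still holds, since $\E I(D)=\|S\|_2^2$ and $\E c(D)^2\le C'/n$.

\paragraph{Step 3: the least favorable populations.}
Let $\alpha=M\bar\Delta n^{-1/2}$, and take $n$ so large that $\alpha<1/2$. For $|t|\le M$ put
\[
x_j=tn^{-1/2}\chi_j(d)\Delta_j(d,\eps),\qquad\Lambda_{t,d}(\eps)=\prod_j(1+x_j).
\]
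Then $|x_j|\le\alpha$ and $\int x_j\,\mathrm d\eps_j=0$. Let $\omega_j=(\eps_j,\xi_j,\zeta_j)$, where $\xi_j$ is Bernoulli with mean $\alpha$, $\zeta_j$ is uniform, and all these variables are independent. Define $\eps^t_j(d)$ in increasing order of $j$. If $\xi_j=0$, set $\eps_j^t(d)=\eps_j$. If $\xi_j=1$, let $\eps_j^t(d)$ be the $\zeta_j$-quantile of the density $1+x_j/\alpha$. This density is viewed as a function of the $j$th shock, with the shock of each parent $k$ set to $\eps_k^t(d)$.

Given the earlier coordinates, $\eps_j^t(d)$ has density $(1-\alpha)+\alpha(1+x_j/\alpha)=1+x_j$. So $\eps^t(d)$ has density $\Lambda_{t,d}$ for each $d$. Colors decrease along a chain of parents, so such a chain has fewer than $L$ steps. Therefore $\eps_j^t(d)$ is $r_0$-local in $(d,\omega)$, where $r_0=2rL+4m+2r$. For each $\omega$ we obtain a population
\[
Y^{t,\omega}(d)=f(d,\eps^t(d)).
\]

For fixed $q\ge2$ we have $\int(1+x_j)^q\,\mathrm d\eps_j=1+O(\alpha^2)$. Integrating in decreasing order of $j$ gives $\E_\eps\Lambda_{t,d}^q=O(1)$. Apply H\"older's inequality with $q=2$ and with $q=2/a$. For any function $\phi$, and any function $\phi'$ bounded by $2$, this gives
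\begin{equation}\label{eq:holder}
\E|\phi(D,\eps^t(D))|\le C'\|\phi\|_2,\qquad\E|\phi'(D,\eps^t(D))|\le C'\{\E|\phi'(D,\eps)|\}^{1-a/2}.
\end{equation}
For fixed $\omega$ and $s\ge r_0$, the function $f_i^{(s-r_0)}(d,\eps^t(d))$ is $s$-local in $d$. So \eqref{eq:holder} gives $\E_\omega\theta_{i,s}(Y^{t,\omega})\le C'\theta_{s-r_0}^{1-a/2}$. This bound is trivial for $s<r_0$, and it vanishes as $s\to\infty$, so pairs in different components contribute nothing to $\kappa_b$. By Assumption~\ref{a:model},
\[
\E_\omega\kappa_b(Y^{t,\omega})\le C'\theta_{b-r_0}^{a/2}\sum_sM_n^\partial(s)\,\theta_{\lfloor s/2\rfloor-1-r_0}^{1-a}\le\bar\rho_b,
\]
where $\bar\rho_b\downarrow0$ does not depend on $n$ or $t$. Choose $0<s_1<s_2<\cdots$ with $\bar\rho_{s_k}\le\eta4^{-k}/2$. Set $\rho_b=1+2\bar\rho_0/\eta$ for $b<s_1$, and $\rho_b=2^{-k}$ for $s_k\le b<s_{k+1}$. Since $\kappa_b$ is nonincreasing in $b$, Markov's inequality at $b=0,s_1,s_2,\ldots$ yields
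\begin{equation}\label{eq:inclass}
\prob\{Y^{t,\omega}\notin\cY_n(\rho)\}\le\eta .
\end{equation}

\paragraph{Step 4: the change in the estimand.}

\begin{lemma}\label{lem:response}
Fix $s$ and $L'$. Let $F=n^{-1/2}\sum_iF_i(d,\eps)$, where the $F_i$ are uniformly bounded, $s$-local, and zero unless $N_i(s)\le L'$. Then
\[
\E_\omega\big|F(d,\eps^t(d))-F(d,\eps)-t\,\E_\eps\{F(d,\eps)\tilde S(d,\eps)\}\big|=o(1).
\]
\end{lemma}

\begin{proof}
Consider $i$ with $N_i(s)\le L'$. Let $\mathcal A_i$ be the smallest set that contains $\cN(i,s)$ and is closed under taking parents. Its size is at most $L'L^L$. The restriction of $\eps^t(d)$ to $\mathcal A_i$ has density $\prod_{j\in\mathcal A_i}(1+x_j)$. Hence
\[
\E_\omega\{F_i(d,\eps^t(d))-F_i(d,\eps)\}=\sum_{j\in\mathcal A_i}\E_\eps(F_ix_j)+O(n^{-1}).
\]
For $j\notin\mathcal A_i$, integration over $\eps_j$ gives $\E_\eps(F_ix_j)=0$. The sum may thus be extended to all $j$. Since $\sum_jx_j=t\tilde S$, the variable inside the absolute value has mean $O(n^{-1/2})$. The differences $F_i(d,\eps^t(d))-F_i(d,\eps)$ are bounded, $(s+r_0)$-local in $\omega$, and nonzero with probability at most $L'\alpha$. By Lemma~\ref{lem:var}(i), the variance is $O(\alpha)$.
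\end{proof}

Taking $F=U$ gives
\begin{equation}\label{eq:Ushift}
\E_\omega\big|U(\eps^t(d))-U(\eps)-t\,c(d)\big|=o(1).
\end{equation}
Next, $n^{1/2}\tau(Y^{t,\omega})=\E_DZ(D,\eps^t(D))$, where $D\sim P$. For any $\eta'>0$, the approximation at the start of Step~1 supplies a sum $F$ as in Lemma~\ref{lem:response} with $\Var(Z-F)\le\eta'^2$. The tilt is left unchanged here. Apply the lemma to $F$, and apply \eqref{eq:holder} to $Z-F-\E(Z-F)$. Since $\E\tilde S=0$, we get
\begin{equation}\label{eq:taushift}
\E_\omega\big|n^{1/2}\tau(Y^{t,\omega})-\E Z-Z_\eps-t\,\E(Z\tilde S)\big|\le C'\eta'+o(1).
\end{equation}
The constant $C'$ does not depend on $\eta'$, so the left side is $o(1)$. Also, \eqref{eq:info} and $\E(ZZ_\times)=v_n$ give $|\E(Z\tilde S)-v_n|\le2\eta\sd(Z)\le C\eta$. Define the remainder $\mathrm{rem}(d)$ by
\begin{equation}\label{eq:expand}
n^{1/2}\tau(Y^{t,\omega})=\E Z+U(\eps^t(d))+tv_n+\mathrm{rem}(d).
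\end{equation}
Combining \eqref{eq:US}, \eqref{eq:info}, \eqref{eq:Ushift} and \eqref{eq:taushift}, we obtain
\begin{equation}\label{eq:rem}
\E_{d\sim Q_n}\E_\omega|\mathrm{rem}(d)|\le CM\eta+o(1).
\end{equation}

\paragraph{Step 5: an information inequality.}
Let
\[
\Omega(t)=\{\omega:Y^{t,\omega}\in\cY_n(\rho)\text{ and }\risk(Q_n,\hat\tau_n;Y^{t,\omega})\ge v_n-\gamma\}.
\]
We show that, for suitable $M$ and $\eta$ and all large $n$, some $t=t_n$ has $\prob\{\Omega(t)\}\ge c_0$. Here $c_0>0$ depends on neither $n$ nor the procedure. When $v_n\le\gamma$ this follows from \eqref{eq:inclass}, so suppose that $v_n>\gamma$.

Draw $t$ from the prior in van Trees' inequality, and draw $d\sim Q_n$ and $\omega$, all independently. For fixed $d$, the score of $\Lambda_{t,d}$ is $n^{-1/2}\sum_j\chi_j\Delta_j/(1+x_j)$. Its terms are martingale differences under $\Lambda_{t,d}$. Each $\Delta_j$ involves at most $L$ shocks, and each of these differs between $\eps^t(d)$ and $\eps$ with probability at most $\alpha$. The Fisher information is therefore $I(d)+O(\alpha)$.

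Let $\hat t$ be the point of $[-M,M]$ nearest to
\[
v_n^{-1}\big\{n^{1/2}\hat\tau_n(d,Y^{t,\omega}(d))-\E Z-U(\eps^t(d))\big\}.
\]
This is a function of $d$ and $\eps^t(d)$ alone. Apply van Trees' inequality for each $d$, and then Jensen's inequality, to get
\[
\E(\hat t-t)^2\ge\{\E_{d\sim Q_n}I(d)+\pi^2/M^2+o(1)\}^{-1}.
\]
Write $\mathrm{err}=n^{1/2}\{\hat\tau_n-\tau(Y^{t,\omega})\}$ and $B=2Mv_n\le CM$. By \eqref{eq:expand},
\[
v_n|\hat t-t|\le\min(|\mathrm{err}|+|\mathrm{rem}|,B).
\]
Define
\[
\Psi(t,\omega)=\bs1\{Y^{t,\omega}\in\cY_n(\rho)\}\,\E_{d\sim Q_n}\min(|\mathrm{err}|,B)^2\in[0,B^2].
\]
The function $x\mapsto\min(x,B)^2$ is $2B$-Lipschitz on $[0,\infty)$. So \eqref{eq:inclass} and \eqref{eq:rem} give
\begin{equation}\label{eq:bayes}
\E\Psi\ge\frac{v_n^2}{\E_{d\sim Q_n}I(d)+\pi^2/M^2+o(1)}-CM^2\eta-o(1).
\end{equation}
By \eqref{eq:info} and the inequality $v^2/(v+x)\ge v-x$, the right side is at least $v_n-\pi^2/M^2-CM^2\eta-o(1)$. Choose $M$, and then $\eta$, so that $\E\Psi\ge v_n-\gamma/2$ for large $n$. It follows that $\prob(\Psi\ge v_n-\gamma)\ge\gamma/(2B^2)$. Since $v_n>\gamma$, this event implies $\omega\in\Omega(t)$. Some value $t_n$ does at least as well as the average over $t$, which proves the claim.

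\paragraph{Step 6: from some populations to almost all.}
Apply Marton's inequality to $\Omega(t_n)$, and let $(\omega,\omega')$ be the resulting coupling. Let $\eps$ and $\xi$ denote the components of $\omega$, and put
\[
Y'=Y^{t_n,\omega'},\qquad\mathcal J=\{j:\omega_j\ne\omega_j'\text{ or }\xi_j=1\}.
\]
Almost surely, $Y'$ belongs to $\cY_n(\rho)$ and has risk at least $v_n-\gamma$. The shocks defining $Y'$ are $r_0$-local in $d$, and they equal $\eps_j$ for all $j\notin\mathcal J$. Since $\E|\mathcal J|\le C'n^{1/2}$, the population $Y'$ is an $r_0$-alteration of $Y^\eps$ with probability tending to one.

To bound the distance, replace $f_i$ by $f_i^{(s)}$ in both populations. The two approximants agree unless $\cN(i,s)$ meets $\mathcal J$. The number of such units $i$ is at most $\sum_{j\in\mathcal J}N_j(s)\le\{nM_n(s,2)|\mathcal J|\}^{1/2}$. The law of $\omega'$ has density at most $1/c_0$ with respect to that of $\omega$. Using \eqref{eq:holder}, we find for every $s$ that
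\[
\E\dist(Y^\eps,Y')\le2\theta_s+C'\theta_s^{1-a/2}/c_0+C'M_n(s,2)^{1/2}n^{-1/4}.
\]
Let $\delta_n^2$ be the infimum of the right side over $s$. Then $\delta_n\to0$, and $\delta_n$ does not depend on the procedure. Markov's inequality gives $\prob\{\dist(Y^\eps,Y')>\delta_n\}\le\delta_n$. Under the coupling $\eps$ has its original law, so the theorem follows. \qed

\subsection{Proof of Theorem~\ref{thm:rigid}}

By condition (ii), there are $s_0$-local events $E_j$ with $Q_n(E_j)-P(E_j)\ge\delta_0$. Let $\varphi_j(d)=\bs1(d\in E_j)-P(E_j)$, and take $\eta\le\delta_0/2$. In Step~2, add the requirement $|\sum_{j\in\cC}\varphi_j(d)|\le\eta|\cC|$ to the definition of a typical cell. Under $P$ the $\varphi_j$ are centered, bounded and local, so \eqref{eq:info} still holds for large $m$. The radius $r_0$ increases by at most $s_0$.

Under $Q_n$, the sum $\sum_{j\in\cC}\varphi_j$ has mean at least $\delta_0|\cC|$. By condition (i), its variance is at most $\sum_{j\in\cC}N_j(3s_0)$. Chebyshev's inequality gives
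\[
\frac1n\sum_jQ_n\{\chi_j(d)=1\}\le\frac{4M_n(3s_0,1)}{\delta_0^2m}.
\]
The bound on the $I_j$ does not depend on $m$, so we can enlarge $m$ until $\E_{d\sim Q_n}I(d)\le\eta$. Then \eqref{eq:bayes} becomes
\[
\E\Psi\ge\frac{v_n^2}{\eta+\pi^2/M^2+o(1)}-CM^2\eta-o(1).
\]
We may assume $R_0>0$. Since $\liminf_nv_n>0$, we can choose $M$, and then $\eta$, so that $\E\Psi\ge R_0+1$ for large $n$. Hence $\prob(\Psi\ge R_0)\ge B^{-2}$, and Step~6 applies without change. \qed

\section{Proofs of Theorems~\ref{thm:noharm} and~\ref{thm:attain} and Proposition~\ref{prop:universal}}\label{sec:C}

In this section, constants may depend on the envelope $\rho$.

\subsection{Proof of Theorem~\ref{thm:noharm}}

Write $b=b_n$ and $N=n^{1/20}=1/\lambda_n$, and take $n$ so large that $b\ge K$. Let $Z^b=Z_{Y^{(b)}}$, so that $\E Z^b=n^{1/2}\tau(Y)$. Conditional expectation is self-adjoint, and hence
\[
\bs c:=\E\hat{\bs c}=n^{-1/2}\sum_i\E(w_iY_i^{(b)}\bs W)=\Cov(\bs W,Z^b).
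\]
It follows that $\bs\beta^*=(\bs\Sigma+\lambda_n\bs I)^{-1}\bs c$ minimizes $\Var(Z^b-\bs\beta^\top\bs W)+\lambda_n\|\bs\beta\|^2$.

Only the $\bs G_j$ with $j\in\cN(i,2b)$ contribute to $\bs H_i$. So $\bs H_i$ is $b$-local with $\|\bs H_i\|\le2N$. This bound and Lemma~\ref{lem:var}(ii), applied to $w_iY_i\bs H_i$, give
\begin{equation}\label{eq:chat}
\|\hat{\bs c}\|+\|\bs c\|\le CN,\qquad\E\|\hat{\bs c}-\bs c\|^2\le Cn^{-1}N^2\{N+\kappa_b(Y)\}\le CN^3/n .
\end{equation}
Expand $\E\|\bs W\|^4$ as a sum over quadruples of units. A quadruple contributes zero unless each of its four indices is within distance $2b$ of another. In that case, either the indices form two close pairs, or one index is close to the other three. There are at most $3n^2N^2+4nN^3$ such quadruples, so $\E\|\bs W\|^4\le CN^2$. By \eqref{eq:chat} and the Cauchy--Schwarz inequality,
\[
\E\{(\hat{\bs\beta}-\bs\beta^*)^\top\bs W\}^2\le N^2\cdot CN\,(\E\|\hat{\bs c}-\bs c\|^2)^{1/2}(\E\|\bs W\|^4)^{1/2}\le CN^{11/2}n^{-1/2}\to0 .
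\]
Also $\E(Z_Y-Z^b)^2\le C\rho_b\to0$ by \eqref{eq:loc}. With $\Xi=Z^b-\E Z^b-\bs\beta^{*\top}\bs W$, we conclude that
\begin{equation}\label{eq:linear}
\E\big[n^{1/2}\{\hat\tau_\adj-\tau(Y)\}-\Xi\big]^2\to0
\end{equation}
uniformly over $\cY_n(\rho)$. Comparison with $\bs\beta=\bs0$ shows that $\Var(\Xi)+\lambda_n\|\bs\beta^*\|^2\le\Var(Z^b)\le C$. In particular, $\sigma_n^2(Y)=\Var(\Xi)+o(1)$.

For (i), let $\Phi(F)=\min_{\bs\beta}\{\Var(F-\bs\beta^\top\bs W)+\lambda_n\|\bs\beta\|^2\}$. Then $\Phi^{1/2}$ is a seminorm bounded by the standard deviation. So $\Var(\Xi)\le\Phi(Z^b)=\Phi(Z_Y)+o(1)$.

For (ii), $\Xi$ is a sum of $n$ centered $b$-local terms. Since $\|\bs\beta^*\|\le CN^{1/2}$, each is bounded by $C(N/n)^{1/2}$. They have a dependency graph with neighborhoods of size at most $N$. The normal approximation bound of Section~\ref{sec:A} is then $O(N^{7/2}n^{-1/2})=o(1)$. Now use \eqref{eq:linear}.

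For (iii), $\hat\Gamma=\hat{\bs c}^\top\bs A\hat{\bs c}$ with $\bs A=(\bs\Sigma+2\lambda_n\bs I)(\bs\Sigma+\lambda_n\bs I)^{-2}$. This matrix is positive definite with norm at most $2N$. Moreover, $\bs c^\top\bs A\bs c=\Var(Z^b)-\Var(\Xi)$. By \eqref{eq:chat}, $\E|\hat\Gamma-\bs c^\top\bs A\bs c|\le CN^{7/2}n^{-1/2}\to0$. \qed

\subsection{Proof of Theorem~\ref{thm:attain}}

We first show that $V=\E(Z_\times^2\mid\eps)$ satisfies
\begin{equation}\label{eq:V}
V=v_n+\op(1).
\end{equation}
Fix $s\ge K$. Let $Z_\times^s=n^{-1/2}\sum_iz_i$ be the interaction component of $n^{-1/2}\sum_iw_if_i^{(s)}$, and let $V_s=\E\{(Z_\times^s)^2\mid\eps\}$. The $z_i$ are bounded and $s$-local, and $\E(z_i\mid\eps)=0$. Thus
\[
V_s=\frac1n\sum_i\ \sum_{j\in\cN(i,2s)}\E(z_iz_j\mid\eps).
\]
The inner sums are $3s$-local and bounded by $CN_i(2s)$. By Lemma~\ref{lem:var}(i), $\Var(V_s)\le CM_n(6s,3)/n\to0$. By the triangle inequality, both $\E(V^{1/2}-V_s^{1/2})^2$ and $\{v_n^{1/2}-(\E V_s)^{1/2}\}^2$ are at most $\E(Z_\times-Z_\times^s)^2$. This is at most $C\theta_s^a$ by \eqref{eq:kappa} and \eqref{eq:loc}. Letting $s\to\infty$ proves \eqref{eq:V}.

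Now fix $\eta>0$ and take $\bs\beta_n$ from Assumption~\ref{a:rich}, so that $\lambda_n\|\bs\beta_n\|^2\to0$. Write $\sd_D$ for the standard deviation over $D$ with the population held fixed. Note that $\sd_D(Z_{Y^\eps}-Z_D)=V^{1/2}$. By Theorem~\ref{thm:noharm}(i), uniformly over $Y'\in\cY_n(\rho)$,
\[
\sigma_n(Y')\le\sd_D(Z_{Y'}-Z_{Y^\eps})+V^{1/2}+\eta+o(1).
\]
If $\dist(Y^\eps,Y')\le\delta_n$, then \eqref{eq:cont} bounds the square of the first term by
\[
C\big[\rho_b+\kappa_b(Y^\eps)+\{M_n(2b,2)\delta_n\}^{1/2}\big]
\]
for every $b\ge K$. This bound does not involve $Y'$. By \eqref{eq:kappa}, its expectation tends to zero when $n\to\infty$ and then $b\to\infty$. Since $\eta$ is arbitrary, \eqref{eq:V} completes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:universal}}

The population $\bar Y$ satisfies $\kappa_b(\bar Y)\le\kappa_b(f)$ and $Z_D=Z_{\bar Y}-\E Z$. By \eqref{eq:kappa} and \eqref{eq:loc}, we can fix $b\ge K$ with $\sd(Z_{\bar Y}-Z_{\bar Y^{(b)}})\le\eta/2$ for all $n$.

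Let $s\ge\max(b,1)$. Let $\psi$ attain the infimum in the definition of homogeneity up to $1/n$. After truncation, $\psi$ has the same uniform bound as the $w_i$. For an integer $L$, put
\[
\psi_i=\bs1\{N_i(s)\le L\}\,\E\big[\psi\{\type_s(i)\}\mid D_{\cN(i,b)}\big].
\]
The conditional expectation averages over i.i.d.\ treatments at the units farther than $b$ from the root. So $\psi_i$ is a function of $\type_s(i)$, and this function is the same for all $i$. Only boundedly many types have at most $L$ units. Hence, once $b_n\ge s$, we have $\psi_i=\bs\beta_n^\top\bs G_i$ with $\|\bs\beta_n\|=O(1)$.

By Jensen's inequality,
\[
\frac1n\sum_i\E\big|w_i\bar Y_i^{(b)}-\psi_i\big|\le\frac1n\sum_i\E\big|w_i\bar Y_i-\psi\{\type_s(i)\}\big|+\frac{CM_n(s,1)}L .
\]
The limit superior of the right side can be made arbitrarily small by choosing $s$, and then $L$. The variables $w_i\bar Y_i^{(b)}-\psi_i$ are bounded and $b$-local, and $b$ has already been fixed. Lemma~\ref{lem:var}(i) therefore gives $\limsup_n\sd(Z_{\bar Y^{(b)}}-\bs\beta_n^\top\bs W)\le\eta/2$ for suitable $s$ and $L$. This verifies Assumption~\ref{a:rich}. \qed

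\end{document}
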